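\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{A Nekhoroshev theorem in the thermodynamic limit for driven and closed lattices of rotors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nekhoroshev stability is the property that all actions of a nearly integrable Hamiltonian system stay close to their initial values for very long times. The classical estimates become empty as the number of degrees of freedom grows. We establish this stability at positive energy density, for lattices of rotors with convex kinetic energy and analytic finite-range couplings of strength $\ep$. The dimension is arbitrary, no quenched disorder is needed, and all bounds are uniform in the volume.
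First, we let the couplings depend periodically on time, at any fixed frequency. For random initial actions, arbitrary initial angles and any $b<1/2$, we prove that a given action moves by at most $\ep^b$ up to the time
$\tau_*=\exp\big(c\log^2(1/\ep)/\log\log(1/\ep)\big)$,
except with probability $1/\tau_*$. This holds also for rotors that are in resonance.
Next, we turn to time-independent couplings. We prove that the net energy entering a region up to time $\tau_*$ is at most a small multiple of the area of its boundary, even in the presence of a temperature gradient.
\end{abstract}

\section{Introduction}

\subsection{Weakly coupled rotors}

A basic example of a nearly integrable many-body system is the rotor lattice
\begin{equation}\label{eq:rotor}
H=\sum_{x\in\La}\frac{p_x^2}{2}-\ep\sum_{x\sim y}\cos(q_x-q_y),\qquad \La\subset\Z^d .
\end{equation}
It describes a classical array of Josephson junctions, with small $\ep$ corresponding to high temperature. At $\ep=0$ every action $p_x$ is conserved. How long does the system remember its actions when $\ep>0$?

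For a fixed number $N=|\La|$ of rotors, the answer is given by Nekhoroshev's theorem \cite{Nek}. In the form due to \cite{LN,Pos}, it says that for small $\ep$ the actions move by at most $C\ep^{1/2N}$ during a time $\exp(c\,\ep^{-1/2N})$. These estimates carry no information once $N$ exceeds $\log(1/\ep)$. In statistical mechanics, however, one takes $N\to\infty$ first, at fixed $\ep$ and fixed energy per site. Resonances of arbitrarily high multiplicity then occur somewhere in the lattice.

Whether any Nekhoroshev-type stability survives this limit is an old question, and the expectations differ. Simulations of large weakly coupled systems show diffusion of the actions at a rate that looks like a power of $\ep$, a regime known as fast Arnold diffusion \cite{CV,MAPS}. On the other hand, Basko's heuristic theory of a related disordered chain \cite{Bas} predicts times of the form $\exp(C\log^3(1/\ep))$.

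In this paper we prove that, for random initial actions, all actions in a large region remain frozen up to the time
\begin{equation}\label{eq:tau}
\tau_*=\exp\Big(c\,\frac{\log^2(1/\ep)}{\log\log(1/\ep)}\Big),
\end{equation}
whatever the size of the system. In particular, the relaxation time exceeds every power of $1/\ep$, in every dimension. The system need not be in equilibrium, and it may be driven periodically.

\subsection{Heuristics and connection to prethermalization}

\subsubsection{Perturbation theory in local norms}

Our starting point is the method of Abanin, De Roeck, Ho and Huveneers \cite{ADHH}. They transform a spin Hamiltonian $\nu N+H$, where $N$ has integer spectrum, into one that almost commutes with $N$. The perturbation series is not expected to converge. But its terms are sums of local pieces, and their size \emph{per site} decreases up to an order that does not depend on the volume. Stopping at that order leaves a very small remainder.

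We do the same, with the kinetic energy in the role of $\nu N$. This brings two difficulties. The denominators are now integer combinations $k\cdot\omega$ of the frequencies of the rotors, and they can be arbitrarily small. Moreover, the frequencies are functions of the actions, so they change in time.

\subsubsection{Resonant islands}

Write $L=\log(1/\ep)$. Up to order $n\leq L$, at most $L^{Cn}$ vectors $k$ involve a given site. For each of them, $|k\cdot\omega|\lesssim\sqrt\ep$ has probability about $\sqrt\ep$. Hence, if $n$ is a small multiple of $L/\log L$, the resonances form rare and well separated islands. This picture goes back to \cite{DH15}.

We eliminate all oscillating terms except some of those that are resonant at time zero. Up to the remainder, the islands then evolve independently, and the actions between them are constant. The motion inside an island can be chaotic. The danger is that it shifts the frequencies enough to create a new resonance, so that the island grows or travels.

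This is excluded by convexity. Each island has its own conserved energy, in a suitable rotating frame, and this energy confines its actions to a small ball. We choose the retained terms island by island, in such a way that no other resonance meets that ball.

\subsubsection{Origin of the time scale}

The radius of the ball can grow by a power of $L$ with each independent resonance in the island. We can therefore handle islands with fewer than $n\sim L/\log L$ independent resonances. Larger islands have density at most $\ep^{n/4}$, and the remainder of the expansion is of size $\ep^{c'n}$. Since disturbances travel at bounded speed, only a volume polynomial in $t$ matters at time $t$. Both errors are thus harmless until a time $\ep^{-c''n}$, which is \eqref{eq:tau}.

\subsection{Previous results}

Confinement by convexity is a classical tool for finitely many degrees of freedom \cite{BG,LN,Pos}. Our Lemma \ref{lem:geometry} is a local version of P\"oschel's construction of resonant blocks \cite{Pos}. Wayne \cite{Way} used the short range of the couplings to bound trajectories in long rotor chains. Stability estimates for infinite lattices were proved in \cite{BFG,BaG}, for configurations that are spatially localized or have finite total energy.

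At positive energy density, Carati and Maiocchi \cite{CM} constructed an extensive adiabatic invariant for a chain of nearly identical oscillators; see \cite{BCM} for a recent survey of related work. Like the dressed operator $N$ of \cite{ADHH}, such an invariant controls one sum of actions and not the individual actions.

The closest result is that of De Roeck and Huveneers \cite{DH15}. For the rotor chain and a nonlinear Schr\"odinger chain, in dimension one and in equilibrium, they prove that the thermal conductivity vanishes to every fixed order in $\ep$, when it is regularized by a finite time or a weak noise. Quantum analogues are in \cite{DH14,BD}. For rotors, our theorems give an explicit time beyond all powers, and they allow any dimension, non-equilibrium data and driving. They also concern individual trajectories. We measure transport by the energy crossing a surface, and we do not derive a Green--Kubo bound.

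Times beyond all powers are also known for spin systems with strong quenched disorder \cite{DHMP,MLL}. There the bare frequencies are fixed parameters, so the motion of resonances does not arise in the same way. To our knowledge, Theorem \ref{thm:main} is the first bound on all individual actions of a translation-invariant lattice, at positive energy density, that holds uniformly in the volume up to an explicit superpolynomial time.

\section{Results for driven lattices}

\subsection{Setup}

Let $\La$ be a finite subset of $\Z^d$, $d\geq1$. Distances in $\Z^d$ are measured in the sup norm. Each site carries an action $p_x\in\R$ and an angle $q_x\in\R/2\pi\Z$. The Hamiltonian is
\[
H=h+\ep\Phi,\qquad h=\sum_{x\in\La}h_x(p_x),\qquad \Phi=\sum_X\Phi_X(p,q,\nu t).
\]
The last sum runs over nonempty sets $X\subset\La$ with $\diam X\leq\ell_0$, where $\ell_0\geq1$ is an integer. The function $\Phi_X$ depends only on the variables in $X$, and $2\pi$-periodically on its last argument. The driving frequency $\nu>0$ is fixed and need not be large.

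All functions are real for real arguments. We assume that there are $\sigma,\mu\in(0,1]$ such that the following hold.
\begin{itemize}
\item[(H1)] Each $h_x$ is holomorphic in the strip $|\mathrm{Im}\,p_x|<\sigma$, with $|h_x''|\leq1/\mu$ there, and $h_x''\geq\mu$ on $\R$.
\item[(H2)] Each $\Phi_X$ is holomorphic and bounded by $1$ when all its arguments have imaginary parts in $(-\sigma,\sigma)$.
\end{itemize}
The Hamiltonian vector field is then globally Lipschitz, so the motion exists for all times.

\subsection{Initial data}

The initial actions are random, and we assume that there is a $\rho<\infty$ with the following property.
\begin{itemize}
\item[(H3)] For every $A\subset\La$, the conditional law of $(p_x(0))_{x\in A}$, given the other initial actions, has a density bounded by $\rho^{|A|}$.
\end{itemize}
Independent actions with bounded densities are an example. Nothing is assumed about the initial angles, which may depend on the actions in any way. We write
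\[
\omega_x=h_x'(p_x(0))
\]
for the initial frequencies.

\subsection{General result}

Fix $0<b<1/2$. Below, $C$ denotes constants that depend only on $b,d,\ell_0,\sigma,\mu,\nu,\rho$. The threshold implied by ``$\ep$ small enough'' depends on the same parameters. Neither depends on $\La$.

\begin{theorem}[Stability of the actions]\label{thm:main}
Assume (H1)--(H3). There is a $c>0$, depending only on $b,d,\ell_0$, such that the following holds for $\ep>0$ small enough, with $\tau_*$ given by \eqref{eq:tau}. For every $\La$ and every $o\in\La$, there is an event $\mathcal G$, determined by the initial actions, with
\[
\mathbb P(\mathcal G)\geq1-1/\tau_* ,
\]
on which, for all initial angles,
\[
|p_x(t)-p_x(0)|\leq\ep^b\qquad\text{for all } |t|\leq\tau_* \text{ and all } x\in\La \text{ with } |x-o|\leq\tau_*.
\]
\end{theorem}

The exponent $b$ cannot exceed $1/2$. Indeed, two rotors coupled as in \eqref{eq:rotor} form a pendulum, and with probability of order $\sqrt\ep$ they exchange an action of order $\sqrt\ep$. We do not prove an upper bound on the stability time, and we do not claim that \eqref{eq:tau} is optimal.

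\subsection{Physical consequences}

\begin{corollary}[Slow diffusion]\label{cor:diffusion}
In the setting of Theorem \ref{thm:main}, for every $x\in\La$,
\[
\mathbb E\sup_{|t|\leq\sqrt{\tau_*}}|p_x(t)-p_x(0)|^2\leq2\ep^{2b}.
\]
\end{corollary}

This follows from the theorem with $o=x$. Since $|\dot p_x|\leq C\ep$ always, the complement of $\mathcal G$ contributes at most $C\ep^2$.

Thus the diffusion coefficient of an action, measured at time $\sqrt{\tau_*}$, is smaller than any power of $\ep$. For the systems considered here, a power-law diffusion rate can only be a crossover, even if the volume is sent to infinity first.

For $h_x=p_x^2/2$ and initial actions with bounded second moments, the corollary also shows that the mean kinetic energy per site changes by $O(\ep^b)$ during this time. This absence of heating does not come from a separation between $\nu$ and the internal frequencies. For Gaussian actions, first-order resonances with the drive occur at a positive density of sites.

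\section{Results for time-independent lattices}

\subsection{General result}

Suppose now that $\Phi$ does not depend on time. Theorem \ref{thm:main} applies, say with $\nu=1$. By itself it does not exclude that energy flows steadily through rotors whose actions hardly change. The next theorem does.

For $A\subset\La$, let
\[
H_A=\sum_{x\in A}h_x+\ep\sum_{X\subset A}\Phi_X
\]
be the energy in $A$. Let $\partial A$ be the set of sites of $A$ that have a nearest neighbour in $\Z^d\setminus A$. We also set
\[
\Omega=1+\max\{|\omega_x|:x\in\La,\ |x-o|\leq\tau_*^2\}.
\]

\begin{theorem}[Absence of transport]\label{thm:energy}
Let $\Phi$ be time-independent. On the event $\mathcal G$ of Theorem \ref{thm:main}, for all initial angles and every $A\subset\{x\in\La:|x-o|\leq\tau_*\}$,
\[
|H_A(t)-H_A(0)|\leq\Omega\,\ep^b\,|\partial A|\qquad\text{for all }|t|\leq\tau_* .
\]
\end{theorem}

The bound involves the boundary of $A$ and not its volume, and it does not grow with $t$.

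\subsection{Example: a temperature gradient}

Consider \eqref{eq:rotor} with coupling $J$ in place of $\ep$. Let the initial actions be independent centred Gaussians with variances $T_x\in[T,2T]$, for an arbitrary profile $(T_x)$. Rescaling actions and time by $\sqrt T$ puts us in the above setting, with $\ep$ a constant multiple of $J/T$.

In the rescaled units, $\Omega\leq C\log(1/\ep)$ except with probability $1/\tau_*$. Hence, with probability at least $1-2/\tau_*$, the heat flux into $A$, per unit area and averaged over $[0,\tau_*]$, is at most $1/\tau_*$ in modulus. At high temperature this is smaller than any power of $J/T$, in every dimension and however steep the profile.

\section{Renormalization of the Hamiltonian}

\subsection{Scales}

Fix $\delta\in(0,1/24]$ with $b\leq1/2-4\delta$, and let $s_0=(\ell_0+1)^d$. The expansion will be stopped at order $n_*$, where
\[
L=\log(1/\ep),\qquad n_*=\Big\lfloor\frac{\delta L}{(d+8)s_0\log L}\Big\rfloor,\qquad \ell=\ell_0n_* .
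\]
This choice gives
\begin{equation}\label{eq:count}
L^{(d+8)s_0n_*}\leq\ep^{-\delta}.
\end{equation}
We also need a minimal radius, a resonance threshold and an enlarged coupling constant:
\[
r_0=\ep^{1/2-\delta},\qquad \alpha=\ep^{1/2-3\delta},\qquad \ep_1=\ep^{1-\delta}=\ep^\delta r_0^2 .
\]
We choose $c$ in \eqref{eq:tau} so that $\tau_*\leq\ep^{-\delta n_*/(10d)}$ for small $\ep$. Throughout, $\ep$ is so small that $n_*$ is large, that $2\ell+1\leq L$ and $s_0n_*\leq L$, and that the powers of $L$ which occur are negligible compared with $\ep^{-\delta/2}$.

The first lemma is a classical Lieb--Robinson bound, in the spirit of \cite{MPPT}. All lemmas of this section are proved in Section \ref{sec:proofs}.

\begin{lemma}\label{lem:LR}
Let $\La'=\{x\in\La:|x-o|\leq\tau_*^2\}$. Let $(p',q')$ be the motion generated by the terms of $H$ inside $\La'$, with the same initial data as $(p,q)$. Then
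\[
|p_x(t)-p'_x(t)|+|q_x(t)-q_x'(t)|\leq\e^{-\tau_*}\qquad\text{for }|x-o|\leq\tau_*,\ |t|\leq\tau_* .
\]
\end{lemma}

It therefore suffices to prove both theorems for $\La'$, with $\ep^b/2$ in place of $\ep^b$. From now on $\La=\La'$. Then $|\La|\leq3^d\tau_*^{2d}$, and so
\begin{equation}\label{eq:volume}
|\La|\,\tau_*\leq\ep^{-n_*/4},\qquad \eta\,|\La|\,\tau_*\leq\ep^2,\qquad\text{where }\ \eta:=|\La|\,\ep^{\delta n_*-1}.
\end{equation}
This volume is still far larger than any power of $1/\ep$, so the expansion must be controlled per site.

\subsection{Resonances}

A \emph{mode} is a pair $m=(k,k_0)\in\Z^\La\times\Z$. Its support is the support of $k$. For a vector $w$ defined on that support, we write
\[
|m|=\sum_x|k_x|+|k_0|,\qquad m\cdot w=\sum_xk_xw_x+k_0\nu,\qquad e_m=\e^{\ii(k\cdot q+k_0\nu t)}.
\]
Let $\cK$ be the set of modes $m\neq0$ with $|m|\leq L^3$ whose support has at most $s_0n_*$ sites and diameter at most $\ell$. By \eqref{eq:count}, the number of modes of $\cK$ with a given site in their support is at most
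\begin{equation}\label{eq:modes}
(2L^3+1)\big((2\ell+1)^d(2L^3+1)\big)^{s_0n_*}\leq\ep^{-\delta}.
\end{equation}

A mode $m\in\cK$ is \emph{resonant} if $|m\cdot\omega|\leq\alpha$. Since $\alpha<\nu$, resonant modes have $k\neq0$. Two resonant modes are \emph{linked} if their supports are at distance at most $\ell$. An \emph{island} is a connected component for this relation. Its support $S$ is the union of the supports of its modes, and its \emph{rank} is the dimension of the span of their vectors $k$.

\begin{lemma}\label{lem:prob}
With probability at least $1-|\La|\ep^{n_*/4}$, every island has rank less than $n_*$.
\end{lemma}

This is the event $\mathcal G$. By \eqref{eq:volume} it has the required probability. We assume that it holds, and the rest of the argument is deterministic.

The supports of different islands are more than $\ell$ apart. We label the islands by their supports $S$. The set $S$ is already covered by the supports of a basis of the span, and its points are connected by steps of length at most $\ell$ within $S$. Hence
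\begin{equation}\label{eq:size}
|S|\leq s_0n_*^2,\qquad \diam S\leq\ell|S| .
\end{equation}
The next lemma splits the modes of an island into two well separated groups. We denote the Euclidean norm by $|\cdot|_2$, and the restriction of $\omega$ to $S$ by $\omega_S$.

\begin{lemma}\label{lem:geometry}
For each island $S$ there are a vector $w\in\R^S$ and a radius $r\in[r_0,\ep^{-\delta}r_0]$ such that $|\omega_S-w|_2\leq r$, and such that every mode $m$ of the island satisfies
\[
m\cdot w=0\qquad\text{or}\qquad|m\cdot\omega|\geq L^5r .
\]
\end{lemma}

We call a mode \emph{slow} if it is zero, or if it belongs to an island and satisfies $m\cdot w=0$ for the vector $w$ of that island. All other modes of $\cK$ are \emph{fast}. Set $r_x=r$ if $x$ lies in an island with radius $r$, and $r_x=r_0$ otherwise. We work on the complex domains
\[
\cB_s=\{p:|p_x-p_x(0)|<sLr_x\ \ \forall x\},\qquad
\cU_s=\cB_s\times\{q:|\mathrm{Im}\,q_x|<sL^{-3}\ \ \forall x\},
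\]
for $0<s\leq4$. The time $t$ is always real.

Write $h'(p)=(h'_x(p_x))_{x}$. For $p\in\cB_4$ and $m\in\cK$, (H1) gives
\[
|m\cdot h'(p)-m\cdot\omega|\leq\frac{4L^4}{\mu}\max_{x:\,k_x\neq0}r_x .
\]
For a fast mode of an island, the right-hand side is at most $L^5r/2$. For a non-resonant mode, it is at most $\alpha/2$. Therefore
\begin{equation}\label{eq:denominator}
|m\cdot h'(p)|\geq r_0\qquad\text{for all fast }m\text{ and all }p\in\cB_4 .
\end{equation}

\subsection{Locality and potentials}

As in \cite{ADHH}, we treat an extensive function as a family of local terms and measure it per site. For $1\leq j\leq n_*$, a \emph{potential of order $j$} is a family $F=(F_X)$, indexed by nonempty sets $X\subset\La$ with $|X|\leq s_0j$ and $\diam X\leq\ell_0j$, of the form
\[
F_X=\sum_mF_{X,m}(p)\,e_m .
\]
The sum runs over modes supported in $X$ with $|m|\leq jL^2$. The coefficients depend only on the actions in $X$ and are holomorphic on $\cB_{4-j/n_*}$. Every mode that occurs is thus zero or in $\cK$. We use the same letter for the function $\sum_XF_X$, and we set
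\[
\|F\|_j=\sup_{x\in\La}\ \sum_{X\ni x}\ \sum_m\ \sup_{\cB_{4-j/n_*}}|F_{X,m}| .
\]
The Poisson bracket is $\{f,g\}=\sum_x(\partial_{q_x}f\,\partial_{p_x}g-\partial_{p_x}f\,\partial_{q_x}g)$. For potentials we define
\begin{equation}\label{eq:bracket}
\{F,G\}_X=\sum_{Y\cup Y'=X,\ Y\cap Y'\neq\emptyset}\{F_Y,G_{Y'}\}.
\end{equation}

\begin{lemma}\label{lem:bracket}
If $F$ and $G$ have orders $i$ and $j$, with $i+j\leq n_*$, then $\{F,G\}$ is a potential of order $i+j$ and
\[
\|\{F,G\}\|_{i+j}\leq\frac{L^4}{r_0}\,\|F\|_i\,\|G\|_j .
\]
\end{lemma}

A \emph{series} is a polynomial $F=\sum_{j=1}^{n_*}\lambda^jF^{(j)}$ in a variable $\lambda$, where $F^{(j)}$ is a potential of order $j$. When taking brackets of series, we discard all powers of $\lambda$ above $n_*$. With the norm $\tn F=\sum_j\ep_1^j\|F^{(j)}\|_j$, the lemma gives
\begin{equation}\label{eq:lie}
\tn{\{F,G\}}\leq\frac{L^4}{r_0}\,\tn F\,\tn G .
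\end{equation}
On $\cU_3$ we have $|e_m|\leq\e^3$ for $m\in\cK$. Hence, on this domain and for every $x$,
\begin{equation}\label{eq:pointwise}
\sum_{X\ni x}|F_X|\leq\e^3\,\frac{|\lambda|}{\ep_1}\,\tn F\qquad\text{for }|\lambda|\leq\ep_1 .
\end{equation}

By (H2), the Fourier coefficients of $\Phi_X$ are bounded by $\e^{-\sigma|m|}$. Let $V$ be the part of $\Phi$ with $|m|\leq L^2$. It is a potential of order one, and
\begin{equation}\label{eq:tail}
v:=\tn{\lambda V}\leq C\ep_1,\qquad \sup_{\cU_3}|\Phi-V|\leq C|\La|\,\e^{-\sigma L^2/2}\leq|\La|\,\ep^{\delta n_*}.
\end{equation}

\subsection{Recursion formulae}

Let $\chi$ be a time-dependent function. Denote by $\Psi^s$ its Hamiltonian flow in an auxiliary time $s$, at frozen $t$, and let $\Psi=\Psi^1$. In the variables $(P,Q)=\Psi^{-1}(p,q)$, the motion is generated by
\begin{equation}\label{eq:hatH}
\widehat H=H\circ\Psi-\int_0^1(\partial_t\chi)\circ\Psi^s\,\dd s
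=h+\ep\Phi\circ\Psi-\int_0^1W\circ\Psi^s\,\dd s ,
\end{equation}
where $W=\partial_t\chi+\{\chi,h\}$. The first equality is seen by adding a momentum conjugate to $t$. The second uses $h\circ\Psi-h=\int_0^1\{h,\chi\}\circ\Psi^s\,\dd s$.

We take $W$ as the unknown. If $W$ is a series that contains only fast modes, the corresponding generator is the series with coefficients
\begin{equation}\label{eq:chi}
\chi_{X,m}(p)=\frac{W_{X,m}(p)}{\ii\,m\cdot h'(p)},\qquad\text{so that}\qquad\tn\chi\leq\frac{\tn W}{r_0}
\end{equation}
by \eqref{eq:denominator}. Write $\cL f=\{f,\chi\}$. Replace $\ep\Phi$ by $\lambda V$ in \eqref{eq:hatH} and expand up to order $n_*$ in $\lambda$. The result is $h+\lambda V-W+\mathcal N(W)$, where
\begin{equation}\label{eq:N}
\mathcal N(W)=\sum_{j\geq1}\Big(\frac{\cL^j(\lambda V)}{j!}-\frac{\cL^jW}{(j+1)!}\Big).
\end{equation}

Let $\Pi$ be the map that keeps the fast modes of a series and deletes the slow ones. Both $\Pi$ and $1-\Pi$ are contractions. We define recursively
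\[
W_0=0,\qquad W_{n+1}=\Pi\big(\lambda V+\mathcal N(W_n)\big).
\]
The coefficient of $\lambda^j$ in $\mathcal N(W)$ involves only coefficients of $W$ of order less than $j$. So the first $n$ coefficients no longer change after $n$ steps, and $W:=W_{n_*}$ is a fixed point. With this $W$, the expansion of the transformed Hamiltonian is $h+D$, where
\[
D:=\lambda V-W+\mathcal N(W)=(1-\Pi)\big(\lambda V+\mathcal N(W)\big)
\]
contains only slow modes. The sets of slow and fast modes are invariant under $m\mapsto-m$, so all these functions are real for real arguments and real $\lambda$.

\subsection{Iterative bounds}

Suppose that $\tn{W_n}\leq2v$. By \eqref{eq:lie} and \eqref{eq:chi}, the corresponding map $\cL$ has norm at most
\[
\theta:=2vL^4/r_0^2\leq CL^4\ep^\delta
\]
on series. Hence $\tn{\mathcal N(W_n)}\leq3v(\e^\theta-1)\leq v$, and $\tn{W_{n+1}}\leq2v$. By induction,
\begin{equation}\label{eq:bounds}
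\tn W,\ \tn D\leq C\ep_1,\qquad\tn\chi\leq C\ep^\delta r_0 .
\end{equation}

\subsection{Bounds on the transformed Hamiltonian}\label{sec:remainder}

Let $\lambda$ be complex with $|\lambda|<\ep_1$. By \eqref{eq:pointwise}, \eqref{eq:bounds} and Cauchy's estimate, we have on $\cU_{5/2}$
\[
|\partial_{q_x}\chi|\leq CL^3\ep^\delta r_0,\qquad|\partial_{p_x}\chi|\leq C\ep^\delta .
\]
So, for $|s|\leq1$, the flow $\Psi^s$ is defined on $\cU_2$ and maps it into $\cU_{5/2}$. It is holomorphic in the initial point and in $\lambda$, and it
\begin{equation}\label{eq:move}
\text{moves each action by at most }\ep^{\delta/2}r_0 .
\end{equation}

On $\cU_2$, consider the function
\[
\lambda V\circ\Psi-\int_0^1W\circ\Psi^s\,\dd s-D .
\]
It is holomorphic in $\lambda$, and bounded by $C|\La|\ep_1\leq|\La|$. Since $\chi=O(\lambda)$, Taylor's formula in $s$ gives $f\circ\Psi^s=\sum_{j\leq n_*}s^j\cL^jf/j!+O(\lambda^{n_*+1})$. By the definition of $D$, our function therefore vanishes to order $n_*+1$ at $\lambda=0$. By the Schwarz lemma, its modulus at $\lambda=\ep$ is at most $|\La|(\ep/\ep_1)^{n_*+1}\leq|\La|\ep^{\delta n_*}$.

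We now set $\lambda=\ep$. Together with \eqref{eq:hatH} and \eqref{eq:tail}, we have shown that
\begin{equation}\label{eq:normalform}
\widehat H=h+D+R,\qquad\sup_{\cU_2}|R|\leq2|\La|\ep^{\delta n_*}.
\end{equation}
By Cauchy's estimate and \eqref{eq:pointwise}, at real points with $P\in\cB_1$ and for every $x$,
\begin{equation}\label{eq:derivatives}
|\partial R|\leq\eta,\qquad\sum_{X\ni x}|D_X|\leq C\ep,\qquad\sum_{X\ni x}|\partial D_X|\leq\ep^{1/2}.
\end{equation}
Here $\partial$ stands for $\partial_{P_x}$ or $\partial_{Q_x}$, and $\eta$ was defined in \eqref{eq:volume}.

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:confinement}

Let $(P(t),Q(t))$ be the motion generated by $\widehat H$, started from the image of $(p(0),q(0))$ under $\Psi^{-1}$. By \eqref{eq:move}, $P(0)\in\cB_1$. As long as $P(t)$ stays in $\cB_1$, the original motion is $(p(t),q(t))=\Psi(P(t),Q(t))$. We consider $|t|\leq\tau_*$ up to the first exit from $\cB_1$, and we show that there is no such exit.

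\emph{Sites outside the islands.} Since $D$ contains only slow modes, it does not depend on the angle at such a site $x$. So $|\dot P_x|\leq\eta$. By \eqref{eq:volume} and \eqref{eq:move},
\begin{equation}\label{eq:outside}
|P_x(t)-p_x(0)|\leq r_0 .
\end{equation}

\emph{Sites in an island.} Fix an island $S$, with $w$ and $r$ as in Lemma \ref{lem:geometry}. Set
\[
D_S^{+}=\sum_{X\cap S\neq\emptyset}D_X,\qquad E_S=\sum_{x\in S}h_x(P_x)+D_S^{+} .
\]
A set $X$ of diameter at most $\ell$ meets at most one island. Hence $E_S$ depends on the variables in $S$ and on actions outside all islands. The remaining part $h+D-E_S$ depends on the variables in the other islands and on actions outside all islands. It follows that
\begin{equation}\label{eq:commute}
\{E_S,h+D\}=0 .
\end{equation}
Moreover, all modes in $D_S^+$ are supported in $S$ and satisfy $m\cdot w=0$. Thus the function $G=E_S-\sum_{x\in S}w_xP_x$ obeys
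\[
\partial_tG+\{G,h+D\}=\partial_tD_S^{+}+\sum_{x\in S}w_x\,\partial_{Q_x}D_S^{+}=0 .
\]
Consequently $\dot G=\{G,R\}$ along the motion. For $x\in S$ we have $|h_x'(P_x)-w_x|\leq CLr$. With \eqref{eq:derivatives}, this shows that the derivatives of $G$ with respect to all $P_x$ and $Q_x$ are bounded by $1$. Hence
\begin{equation}\label{eq:G}
|G(t)-G(0)|\leq2|\La|\eta\tau_*\leq2\ep^2 .
\end{equation}

Let $\Delta(t)=(P_x(t)-p_x(0))_{x\in S}$, and define
\[
g(\Delta)=\sum_{x\in S}\big(h_x(p_x(0)+\Delta_x)-h_x(p_x(0))-w_x\Delta_x\big).
\]
Up to a constant, $G=g(\Delta)+D_S^+$. From (H1) and $|\omega_S-w|_2\leq r$ we get
\[
\frac\mu2|\Delta|_2^2-r|\Delta|_2\leq g(\Delta)\leq\frac1{2\mu}|\Delta|_2^2+r|\Delta|_2 .
\]
By \eqref{eq:size} and \eqref{eq:move}, $|\Delta(0)|_2\leq r$. By \eqref{eq:size} and \eqref{eq:derivatives}, $|D_S^+|\leq C\ep|S|\leq r^2$. Then \eqref{eq:G} gives $g(\Delta(t))\leq5r^2/\mu$, and therefore
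\begin{equation}\label{eq:inside}
|\Delta(t)|_2\leq5r/\mu .
\end{equation}

\emph{Conclusion.} Since $L>5/\mu$, the bounds \eqref{eq:outside} and \eqref{eq:inside} keep $P(t)$ away from the boundary of $\cB_1$. So there is no exit for $|t|\leq\tau_*$. Using \eqref{eq:move} once more, we obtain
\[
|p_x(t)-p_x(0)|\leq Cr_x\leq C\ep^{1/2-2\delta}\leq\ep^b/2 .
\]
This proves the theorem. \qed

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:LR}}

Lift the angles to $\R$, and let $u_x=|p_x-p_x'|+|q_x-q_x'|$. By symmetry we consider $t\geq0$. By (H2) and Cauchy's estimate, the first and second derivatives of each $\Phi_X$ are bounded on the real domain. Together with (H1), this first gives $u_x(t)\leq C\tau_*^2$ for all $x\in\La'$ and $t\leq\tau_*$.

If $|x-o|\leq\tau_*^2-\ell_0$, the two motions obey the same equation at $x$. Its right-hand side is a Lipschitz function of the variables within distance $\ell_0$ of $x$, so
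\[
u_x(t)\leq C\int_0^t\max_{|y-x|\leq\ell_0}u_y(s)\,\dd s .
\]
For $|x-o|\leq\tau_*$, we can iterate this $N=\lfloor\tau_*^2/(2\ell_0)\rfloor$ times. We find $u_x(t)\leq C\tau_*^2(C\tau_*)^N/N!\leq\e^{-\tau_*}$. \qed

\subsection{Proof of Lemma \ref{lem:prob}}

Suppose that an island has rank at least $n_*$. We claim that it contains modes $m^{1},\dots,m^{n_*}$, with linearly independent vectors $k^{1},\dots,k^{n_*}$, such that the support of each $m^{j+1}$ is within distance $\ell$ of the union of the preceding supports.

Choose $m^1$ arbitrarily. Given $m^1,\dots,m^j$ with $j<n_*$, let $M$ be the span of $k^1,\dots,k^j$. The island contains modes with $k\in M$ and modes with $k\notin M$. Since it is connected, a mode of the second kind is linked to one of the first kind. The support of the latter lies in the union of the supports of $m^1,\dots,m^j$. We take the former as $m^{j+1}$, and the claim follows.

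By \eqref{eq:modes}, the number of sequences in $\cK$ with these properties is at most
\[
|\La|\,\big(s_0n_*^2(2\ell+1)^d\ep^{-\delta}\big)^{n_*}\leq|\La|\,\ep^{-2\delta n_*}.
\]
Fix one of them. There is a set $A$ of $n_*$ sites for which the matrix $(k^j_x)_{j\leq n_*,\,x\in A}$ is invertible. Its entries are integers, so its determinant has modulus at least $1$.

Condition on the initial actions outside $A$. The conditions $|m^j\cdot\omega|\leq\alpha$ then confine $\omega_A$ to a set of volume at most $(2\alpha)^{n_*}$. By (H1) and (H3), the conditional density of $\omega_A$ is at most $(\rho/\mu)^{n_*}$. Hence all modes of the sequence are resonant with probability at most $(2\alpha\rho/\mu)^{n_*}\leq\ep^{(1/2-4\delta)n_*}$. The union bound gives $|\La|\ep^{(1/2-6\delta)n_*}\leq|\La|\ep^{n_*/4}$. \qed

\subsection{Proof of Lemma \ref{lem:geometry}}

Consider families $m^1,\dots,m^j$ of modes of the island for which $k^1,\dots,k^j$ are linearly independent. On $\mathcal G$, necessarily $j<n_*$. To such a family we associate the affine space
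\[
\mathcal P=\{w\in\R^S:m^i\cdot w=0\text{ for }i=1,\dots,j\}
\]
and the $j$-dimensional volume $\mathsf v$ of the parallelepiped spanned by the $k^i$. The number $\mathsf v^2$ is the determinant of their Gram matrix, and hence a positive integer. So $1\leq\mathsf v\leq L^{3j}$.

Call the family \emph{admissible} if its Euclidean distance to $\omega_S$ satisfies
\[
\dist(\omega_S,\mathcal P)\leq r:=r_0\,\frac{(3L^5)^j}{\mathsf v}.
\]
The empty family, with $\mathcal P=\R^S$ and $\mathsf v=1$, is admissible. Take an admissible family of maximal length, and let $w$ be the point of $\mathcal P$ closest to $\omega_S$. Then $|\omega_S-w|_2\leq r$, and $r_0\leq r\leq\ep^{-\delta}r_0$ by \eqref{eq:count}.

Let $M$ be the span of the $k^i$, and let $m=(k,k_0)$ be any mode of the island. We have
\begin{equation}\label{eq:mw}
|m\cdot w|\leq|m\cdot\omega|+L^3r .
\end{equation}

\emph{Case $k\notin M$.} Suppose that $|m\cdot\omega|<L^5r$. Let $k^\perp$ be the component of $k$ orthogonal to $M$. Moving from $w$ in the direction $\pm k^\perp$, we stay in $\mathcal P$, and we reach the hyperplane $\{w':m\cdot w'=0\}$ after a distance $|m\cdot w|/|k^\perp|_2$. Let $\mathcal P'$ be the affine space of the family enlarged by $m$. By \eqref{eq:mw} and $|k^\perp|_2\leq L^3$,
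\[
\dist(\omega_S,\mathcal P')\leq r+\frac{2L^5r}{|k^\perp|_2}\leq\frac{3L^5r}{|k^\perp|_2}=r_0\,\frac{(3L^5)^{j+1}}{\mathsf v\,|k^\perp|_2}.
\]
The volume of the enlarged family is $\mathsf v|k^\perp|_2$. So this family is admissible, which contradicts maximality. Hence $|m\cdot\omega|\geq L^5r$.

\emph{Case $k\in M$.} Write $k=\sum_ic_ik^i$. By Cramer's rule for the Gram matrix, $c_i\in\mathsf v^{-2}\Z$. Since $w\in\mathcal P$,
\[
m\cdot w=\nu\Big(k_0-\sum_ic_ik_0^i\Big)\in\nu\,\mathsf v^{-2}\,\Z .
\]
On the other hand, $m$ is resonant. By \eqref{eq:mw} and \eqref{eq:count},
\[
|m\cdot w|\leq2\alpha<\nu\ep^\delta\leq\nu L^{-6n_*}\leq\nu\,\mathsf v^{-2}.
\]
Hence $m\cdot w=0$. \qed

\subsection{Proof of Lemma \ref{lem:bracket}}

If $Y$ and $Y'$ intersect, the cardinality and the diameter of $Y\cup Y'$ are bounded by the sums of those of $Y$ and $Y'$. Modes add under the bracket. So $\{F,G\}$ has order $i+j$.

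For single Fourier components $f=F_{Y,m}$ and $g=G_{Y',m'}$,
\[
\{fe_m,ge_{m'}\}=\ii\sum_x\big(k_x\,f\,\partial_{p_x}g-k'_x\,g\,\partial_{p_x}f\big)\,e_{m+m'} .
\]
In each variable, the polydisc of order $i+j$ lies at distance at least $Lr_0/n_*$ from the boundaries of the polydiscs of orders $i$ and $j$. Also $|m|+|m'|\leq n_*L^2$. By Cauchy's estimate, the coefficient of $e_{m+m'}$ is therefore bounded by
\[
\frac{n_*^2L}{r_0}\,\sup|f|\,\sup|g|\leq\frac{L^3}{r_0}\,\sup|f|\,\sup|g| ,
\]
where the suprema are over the polydiscs of orders $i$ and $j$, respectively.

It remains to sum over $m,m'$ and over intersecting pairs $Y,Y'$ whose union contains a given site $x$. For the pairs with $x\in Y$, we first sum over the sets $Y'$ that contain one of the at most $s_0i$ sites of $Y$, and then over $Y\ni x$. This gives at most $s_0i\,(L^3/r_0)\|F\|_i\|G\|_j$. The pairs with $x\in Y'$ give the same bound with $s_0j$ in place of $s_0i$. We conclude because $s_0(i+j)\leq L$. \qed

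\subsection{Proof for the time-independent setup}

We prove Theorem \ref{thm:energy}. Only modes with $k_0=0$ now occur in the recursion, so $\chi$, $\Psi$, $D$ and $R$ do not depend on $t$. We first express $H_A$ in the new variables, and then show that it is conserved up to boundary terms.

Let $h_A=\sum_{x\in A}h_x$, and let $V_A$ be the potential that consists of the terms $V_X$ with $X\subset A$. Define the series
\[
W^A_X=\{\chi_X,h_A\},\qquad
D^A=\lambda V_A-W^A+\sum_{j\geq1}\Big(\frac{\cL^j(\lambda V_A)}{j!}-\frac{\cL^jW^A}{(j+1)!}\Big).
\]
We have $W^A_X=W_X$ if $X\subset A$, and $W_X^A=0$ if $X\cap A=\emptyset$. By \eqref{eq:bracket}, the $X$-component of a bracket involves only components indexed by subsets of $X$. Comparing with \eqref{eq:N}, we obtain
\begin{equation}\label{eq:local}
D^A_X=D_X\quad\text{if }X\subset A,\qquad D_X^A=0\quad\text{if }X\cap A=\emptyset .
\end{equation}

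On $\cB_4$ we have $|h_x'|\leq2\Omega$. Hence \eqref{eq:bounds} gives $\tn{W^A},\tn{D^A}\leq C\Omega L^3\ep^{1/2}$. Moreover,
\[
(h_A+\lambda V_A)\circ\Psi=h_A+\lambda V_A\circ\Psi-\int_0^1W^A\circ\Psi^s\,\dd s ,
\]
and the expansion of the right-hand side up to order $n_*$ is $h_A+D^A$. We apply the Schwarz lemma as in Section \ref{sec:remainder}, and use \eqref{eq:pointwise}, \eqref{eq:tail} and \eqref{eq:volume}. At $\lambda=\ep$, on $\cU_2$ and for every $x$, this gives
\begin{equation}\label{eq:HA}
|H_A\circ\Psi-h_A-D^A|\leq C\Omega|\La|\ep^{\delta n_*}\leq\Omega\ep^2,\qquad\sum_{X\ni x}|D_X^A|\leq\Omega\ep^{1/2}.
\end{equation}

Call an island \emph{interior} if all sites of $\Z^d$ within distance $\ell$ of it belong to $A$. Using \eqref{eq:local}, we split
\[
h_A+D^A=I+B .
\]
The part $I$ consists of the energies $E_S$ of the interior islands, together with all terms $h_x$, $x\in A$, and $D_X$, $X\subset A$, that touch no island. The part $B$ consists of the remaining terms. These are the $h_x$ with $x\in A$ in a non-interior island, the $D_X$ with $X\subset A$ meeting such an island, and the $D_X^A$ with $X$ meeting both $A$ and its complement.

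\emph{The bulk part.} The terms that touch no island depend only on actions outside the islands, and so they commute with $h+D$. With \eqref{eq:commute}, we get $\{I,h+D\}=0$. The first derivatives of $I$ are bounded by $C\Omega$ at real points with $P\in\cB_1$, where the motion remains by Section \ref{sec:confinement}. Hence, by \eqref{eq:derivatives} and \eqref{eq:volume},
\[
|I(t)-I(0)|\leq C\Omega|\La|\eta\tau_*\leq C\Omega\ep^2 .
\]

\emph{The boundary part.} Let $A'$ be the set of sites of $A$ within distance $\ell'=\ell(s_0n_*^2+1)$ of $\Z^d\setminus A$. Then $|A'|\leq(2\ell'+1)^d|\partial A|\leq L^{4d}|\partial A|$. By \eqref{eq:size}, every term of $B$ involves a site of $A'$. By \eqref{eq:inside}, each term $h_x(P_x)$ of $B$ changes by at most $C\Omega\ep^{1/2-2\delta}$. The other terms are controlled by the second bound in \eqref{eq:HA}. Therefore
\[
|B(t)-B(0)|\leq C\Omega L^{4d}\ep^{1/2-2\delta}|\partial A| .
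\]

Adding these two estimates and the error in \eqref{eq:HA}, we find $|H_A(t)-H_A(0)|\leq\tfrac12\Omega\ep^b|\partial A|$ in the reduced volume. By Lemma \ref{lem:LR}, returning to the original volume changes $H_A(t)$ by at most $C\Omega|A|\e^{-\tau_*}\leq\tfrac12\Omega\ep^b$. This proves the theorem. \qed

\begin{thebibliography}{99}
\small
\bibitem{ADHH} D.~Abanin, W.~De~Roeck, W.~W.~Ho, F.~Huveneers. A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems. \emph{Commun. Math. Phys.} 354 (2017), 809--827.
\bibitem{BCM} D.~Bambusi, A.~Carati, A.~Maiocchi. A survey on rigorous results for the dynamics of periodic FPU chains. arXiv:2606.07018.
\bibitem{BaG} D.~Bambusi, A.~Giorgilli. Exponential stability of states close to resonance in infinite-dimensional Hamiltonian systems. \emph{J. Stat. Phys.} 71 (1993), 569--606.
\bibitem{Bas} D.~M.~Basko. Weak chaos in the disordered nonlinear Schr\"odinger chain: destruction of Anderson localization by Arnold diffusion. \emph{Ann. Phys.} 326 (2011), 1577--1655.
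\bibitem{BFG} G.~Benettin, J.~Fr\"ohlich, A.~Giorgilli. A Nekhoroshev-type theorem for Hamiltonian systems with infinitely many degrees of freedom. \emph{Commun. Math. Phys.} 119 (1988), 95--108.
\bibitem{BG} G.~Benettin, G.~Gallavotti. Stability of motions near resonances in quasi-integrable Hamiltonian systems. \emph{J. Stat. Phys.} 44 (1986), 293--338.
\bibitem{BD} A.~Bols, W.~De~Roeck. Asymptotic localization in the Bose--Hubbard model. \emph{J. Math. Phys.} 59 (2018), 021901.
\bibitem{CM} A.~Carati, A.~M.~Maiocchi. Exponentially long stability times for a nonlinear lattice in the thermodynamic limit. \emph{Commun. Math. Phys.} 314 (2012), 129--161.
\bibitem{CV} B.~V.~Chirikov, V.~V.~Vecheslavov. Arnold diffusion in large systems. \emph{JETP} 85 (1997), 616--624.
\bibitem{DH14} W.~De~Roeck, F.~Huveneers. Asymptotic quantum many-body localization from thermal disorder. \emph{Commun. Math. Phys.} 332 (2014), 1017--1082.
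\bibitem{DH15} W.~De~Roeck, F.~Huveneers. Asymptotic localization of energy in nondisordered oscillator chains. \emph{Comm. Pure Appl. Math.} 68 (2015), 1532--1568.
\bibitem{DHMP} W.~De~Roeck, F.~Huveneers, B.~Meeus, O.~A.~Pro\'sniak. Rigorous and simple results on very slow thermalization, or quasi-localization, of the disordered quantum chain. \emph{Physica A} 631 (2023), 129245.
\bibitem{LN} P.~Lochak, A.~I.~Neishtadt. Estimates of stability time for nearly integrable systems with a quasiconvex Hamiltonian. \emph{Chaos} 2 (1992), 495--499.
\bibitem{MPPT} C.~Marchioro, A.~Pellegrinotti, M.~Pulvirenti, L.~Triolo. Velocity of a perturbation in infinite lattice systems. \emph{J. Stat. Phys.} 19 (1978), 499--510.
\bibitem{MLL} B.~T.~McDonough, M.~Lemm, A.~Lucas. Non-perturbatively slow spread of quantum correlations in non-resonant systems. arXiv:2510.11831.
\bibitem{MAPS} M.~Mulansky, K.~Ahnert, A.~Pikovsky, D.~L.~Shepelyansky. Strong and weak chaos in weakly nonintegrable many-body Hamiltonian systems. \emph{J. Stat. Phys.} 145 (2011), 1256--1274.
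\bibitem{Nek} N.~N.~Nekhoroshev. An exponential estimate of the time of stability of nearly-integrable Hamiltonian systems. \emph{Russian Math. Surveys} 32:6 (1977), 1--65.
\bibitem{Pos} J.~P\"oschel. Nekhoroshev estimates for quasi-convex Hamiltonian systems. \emph{Math. Z.} 213 (1993), 187--216.
\bibitem{Way} C.~E.~Wayne. Bounds on the trajectories of a system of weakly coupled rotators. \emph{Commun. Math. Phys.} 104 (1986), 21--36.
\end{thebibliography}

\end{document}
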